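\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{setting}[defn]{Setting}
\newtheorem{exmpl}[defn]{Example}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introprop}[introthm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Eff}{\operatorname{Eff}_W}
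\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Kawamata's Albanese theorem in numerical dimension zero\\ and positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We prove that the Albanese morphism $a\colon X\to A$ of a smooth projective $k$-variety of numerical Kodaira dimension zero satisfies $a_*\cO_X=\cO_A$. This is the numerical form of a theorem of Kawamata. We assume nothing about $p$, the dimension, ordinarity, separability or the fibres of $a$, and we do not use minimal models.

For a projective pair with nef anti-log canonical divisor which admits a log resolution, we show that the Albanese morphism is surjective if the pair is log canonical, and a fibration if it is klt. An example shows that the second statement fails for log canonical pairs.

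The proofs attach to each divisor a height, which measures its positivity along the abelian variety. Every Frobenius splitting of the function field gives a direction in which this height does not decrease.
\end{abstract}

\tableofcontents

\section{Introduction}
The Albanese morphism $a\colon X\to A$ is a basic tool for studying varieties whose canonical class is not positive. In characteristic zero, Kawamata \cite{Kaw81} proved that it is a \emph{fibration}, i.e.\ $a_*\cO_X=\cO_A$, whenever $X$ is smooth and projective with $\kappa(X)=0$. Zhang \cite{Zha05} obtained the same conclusion for log canonical pairs $(X,\Delta)$ with $-(K_X+\Delta)$ nef. This extends the projective case of a conjecture of Demailly, Peternell and Schneider.

In characteristic $p$ the fibres of $a$ can be non-reduced, and the Cartier operator can annihilate every global form. Hacon, Patakfalvi and Zhang \cite{HPZ19} proved Kawamata's theorem when $a$ is generically finite. They also proved surjectivity when the Frobenius stable Kodaira dimension is zero; see \cite{Bau24} for the fibration property under hypotheses of this kind. They left the case without Frobenius stable forms open, because it provides no useful Cartier module on $A$. Ejiri \cite{Eji22} proved subadditivity theorems for the numerical Kodaira dimension when the generic fibre has nef canonical divisor.

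For pairs with $-(K_X+\Delta)$ nef, Ejiri \cite{Eji17} treated Albanese morphisms with $F$-pure general fibres. The work closest to ours is that of Ejiri and Patakfalvi \cite{EP23}. They proved that $a$ is surjective if the pair is strongly $F$-regular of index prime to $p$. They also showed that $a$ is then a fibration, provided that the fibration in its Stein factorization is separable. Relative dimension one is studied in \cite{CWZ23,GLZ25}; see also the recent article \cite{FZ26} on varieties with nef anticanonical divisor.

In this article we treat Nakayama's numerical Kodaira dimension $\kappa_\sigma$ without any nefness or Frobenius stability assumption. We also treat the singularities of the minimal model program, which need not be $F$-pure.

\subsection*{The Albanese morphism in numerical dimension zero}
Our main result is the following.

\begin{introthm}[Theorem \ref{thm:main} and Corollary \ref{cor:kawamata}]\label{intro:A}
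Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$, with $\kappa_\sigma(K_X)=0$. Then:
\begin{enumerate}[label=(\alph*)]
\item The Albanese morphism of $X$ is a fibration. In particular, it is surjective with connected fibres.
\item We have $b_1(X)\le 2\dim X$, with equality if and only if $X$ is birational to an abelian variety.
\end{enumerate}
The same holds with $K_X+\Delta+M$ in place of $K_X$, if $(X,\Delta)$ is strongly $F$-regular and $M$ is a nef $\Q$-divisor.
\end{introthm}

\begin{rmk*}
The abundance conjecture predicts that $\kappa(X)=\kappa_\sigma(K_X)$. Theorem \ref{intro:A} thus proves Kawamata's statement in characteristic $p$ for every variety which satisfies this equality. We do \emph{not} prove it under the sole assumption $\kappa(X)=0$.
\end{rmk*}

For singular pairs we obtain:

\begin{introthm}[Theorem \ref{thm:lc} and Corollary \ref{cor:klt}]\label{intro:B}
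Let $(X,\Delta)$ be a projective pair in characteristic $p$ with $-(K_X+\Delta)$ nef.
\begin{enumerate}[label=(\alph*)]
\item If $(X,\Delta)$ is log canonical and admits a log resolution, or if it is sharply $F$-pure, then the Albanese morphism of $X$ is surjective.
\item If $(X,\Delta)$ is klt and admits a log resolution, then the Albanese morphism of $X$ is a fibration.
\end{enumerate}
\end{introthm}

\begin{rmk*}
The new content of Theorem \ref{intro:B} concerns pairs which are not strongly $F$-regular. Log resolutions exist in dimension at most three \cite{CP08}. See \cite{PS26} for recent announcements on resolution in higher dimension; we do not use them. Theorem \ref{intro:A} requires no resolution.
\end{rmk*}

In contrast with characteristic zero, the two parts of Theorem \ref{intro:B} cannot be merged.

\begin{introprop}[Example \ref{ex:lc}]
In characteristic $2$ there is a smooth projective threefold $X$ with a smooth divisor $S$ such that $K_X+S\equiv0$ and the Albanese morphism of $X$ is not a fibration.
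\end{introprop}

\subsection*{A short overview of the proof}
Let $f\colon X\to B$ be a morphism to a variety which is finite over an abelian variety. The height $\varphi(E)$ of an effective divisor $E$ is, asymptotically, the largest slope of a subsheaf of $f_*\cO_X(E)$ containing the section $1$. It is a concave function of $E$, and we study its directional derivatives $\lambda_E$.

A Frobenius splitting $T$ of the function field determines a $\Q$-divisor $K_T\sim_\Q K_X$. Since $T$ fixes $1$ and the cotangent bundle of an abelian variety is trivial, we get $\lambda_E(K_T)\ge0$. On a smooth variety, finitely many splittings suffice to have some $K_T\le0$ near every point. A partition of unity then gives $\varphi(E)\ge0$ whenever $E-mK_X$ is ample and the support of $E$ contains the $K_T$.

If $a$ is not a fibration, the global one-forms of $A$ degenerate on the Stein factorization. We turn this into a strict inequality, so that the height of $mK_X$ plus a fixed divisor grows linearly in $m$. This forces $\kappa_\sigma(K_X)\ge1$.

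Several ingredients have earlier sources. The self-improving inequality in Proposition \ref{prop:cartier} is in the style of Popa--Schnell \cite{PS14}. The use of one fixed twist for all $m$ recalls Siu's proof of the invariance of plurigenera \cite{Siu98}, and our height is modelled on the filtered linear series of \cite{BC11}. The filtration of $F^*F_*$ is the classical one, see \cite{Sun08}. Global generation via Frobenius and regularity goes back to \cite{Kee08}. The foliation defined by the Albanese morphism is used in \cite{HPZ19,EP23}.

\subsection*{Why do we use splittings of the function field?}
The Cartier operator on global sections may be nilpotent, and then it carries no information. A splitting of the function field is never nilpotent. It has poles, but these can be absorbed into one fixed divisor, which the numerical dimension does not see. This fixed divisor is also the reason why our method controls $\kappa_\sigma$ and not $\kappa$.

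\subsection*{Linear outline}
\paragraph{Section \ref{sec:splittings}: Recollection on Frobenius splittings.} We fix the dictionary between splittings and divisors, and recall a canonical bundle formula for inseparable covers.
\paragraph{Section \ref{sec:slopes}: Slopes of sheaves over abelian varieties.} We introduce two slope functions and bound the slopes of Frobenius pushforwards.
\paragraph{Section \ref{sec:heights}: Heights of divisors.} We define $\varphi$ and $\lambda_E$, and prove the two inequalities on which the article rests.
\paragraph{Section \ref{sec:albanese}: The Albanese morphism.} We deduce Theorems \ref{intro:A} and \ref{intro:B} and give the example.

\subsection*{Notation}
Varieties are integral and defined over $k$. We write $F$ for the absolute Frobenius. A \emph{divisor} on a normal variety is a Weil $\Q$-divisor, and $\cO_X(E)$ is the sheaf of rational functions $g$ with $\dv g+E\ge0$. A \emph{pair} $(X,\Delta)$ consists of a normal variety $X$ and a divisor $\Delta\ge0$ with $K_X+\Delta$ $\Q$-Cartier. Log resolutions are projective. An open subset is \emph{big} if its complement has codimension at least two.

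For a divisor $D$ on a smooth projective variety, $\kappa_\sigma(D)=0$ means that $D$ is pseudo-effective and that $h^0(\lfloor mD\rfloor+L)=o(m)$ for every integral divisor $L$, cf.\ \cite[Chapter V]{Nak04}.

\section{Recollection on Frobenius splittings}\label{sec:splittings}
This section collects standard material in the form in which we need it. A general reference is \cite{BS13}. Throughout, $X$ is a normal projective variety of dimension $n$.

\subsection{Splittings and divisors}
\begin{defn}
A \emph{rational splitting} of level $q=p^e>1$ is an additive map $T\colon k(X)\to k(X)$ with $T(g^qh)=gT(h)$ and $T(1)=1$.
\end{defn}

Duality gives $\mathcal Hom(F^e_*\cO_X,\cO_X)\cong F^e_*\cO_X((1-q)K_X)$. So $T$ determines an integral divisor $\Sigma_T\sim(1-q)K_X$ such that $T(\cO_X(qE+\Sigma_T))\subseteq\cO_X(E)$ for all integral $E$. By induction,
\begin{equation}\label{eq:iterate}
T^j\bigl(\cO_X(q^jE+n_j\Sigma_T)\bigr)\subseteq\cO_X(E),\qquad n_j=\frac{q^j-1}{q-1}.
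\end{equation}
We put $K_T=-\Sigma_T/(q-1)$, so that $K_T\sim_\Q K_X$.

\begin{exmpl}\label{ex:cartier}
Let $x_1,\dots,x_n$ be a separating transcendence basis of $k(X)$. Every rational function is uniquely a sum $\sum g_\beta^px^\beta$ with $0\le\beta_i<p$. Sending it to $g_0$ is a rational splitting $T$ of level $p$. It is the Cartier operator in the basis $\omega=d\log x_1\wedge\dots\wedge d\log x_n$, and $K_T=\dv\omega$ on every normal model of $k(X)$.
\end{exmpl}

\begin{lem}\label{lem:uniform}
Let $X$ be smooth and let $T$ be as in Example \ref{ex:cartier}. There is an effective integral divisor $R$ such that, for every integral divisor $L$ and every $e\geq1$,
\[
T^e\bigl(\cO_X(p^eL)\bigr)\subseteq\cO_X(L+R)\qquad\text{and}\qquad \vol(L)\le n!\,h^0(L+R).
\]
\end{lem}
\begin{proof}
Let $R$ be the sum of the positive part of $K_T$ and the polar divisors of the $x_i$. Let $q=p^e$ and $0\le\beta_i<q$. Then $x^\beta\cO_X(qL)\subseteq\cO_X(q(L+R)-(q-1)K_T)$, so \eqref{eq:iterate} gives $T^e(x^\beta\cO_X(qL))\subseteq\cO_X(L+R)$. The semilinear map $s\mapsto(T^e(x^\beta s))_\beta$ is injective. Hence $h^0(qL)\le q^nh^0(L+R)$, and we let $e\to\infty$.
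\end{proof}

\subsection{Singularities}
A pair $(X,\Delta)$ is \emph{strongly $F$-regular} if, for every effective integral divisor $P$ and every point $x$, there is a rational splitting $T$ of some level $q$ with
\[
K_T+\Delta\le-\frac{P}{q-1}\quad\text{near }x.
\]
It is \emph{sharply $F$-pure} if this holds for $P=0$. If $X$ is smooth and $\Delta$ has simple normal crossing support and coefficients less than $1$, then $(X,\Delta)$ is strongly $F$-regular \cite{HW02}.

\begin{defn}
A pair $(X,\Delta)$ is \emph{covered by splittings} if there are a proper birational morphism $\mu\colon X'\to X$ with $X'$ normal, a finite open cover $X'=\bigcup X'_i$, and rational splittings $T_i$ such that $\mu^*(K_{T_i}+\Delta)\le0$ on $X'_i$.
\end{defn}

\begin{lem}\label{lem:covered}
Sharply $F$-pure pairs are covered by splittings. So are log canonical pairs which admit a log resolution.
\end{lem}
\begin{proof}
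In the first case take $X'=X$. In the second, let $\mu$ be a log resolution and write $K_{X'}+\Delta'=\mu^*(K_X+\Delta)$. At a closed point of $X'$ choose regular parameters $x_i$ such that $\Delta'$ is locally supported on $x_1\cdots x_n=0$. For $T$ and $\omega$ as in Example \ref{ex:cartier}, we have $\mu^*(K_T+\Delta)=\dv_{X'}\omega+\Delta'$. This is $\le0$ near the point, because the coefficients of $\Delta'$ are at most $1$.
\end{proof}

\subsection{Inseparable covers}
We use the following formula \cite[Corollary 3.4]{Eke87}. If $X$ is smooth and $\rho\colon X\to X/\cF$ is the quotient by a saturated subsheaf $\cF\subseteq T_X$ which is closed under brackets and $p$-th powers, then
\begin{equation}\label{eq:foliation}
\rho^*K_{X/\cF}\sim K_X-(p-1)\det\cF.
\end{equation}

\begin{lem}\label{lem:foliation}
Let $X$ be smooth and let $k\subseteq K\subseteq k(X)$ be a subfield. Let $\cG\subseteq\Omega_X$ be the saturated subsheaf generically spanned by $dK$, and write $\det\cG\cong\cO_X(G)$. Let $\nu\colon X''\to X$ be the normalization of $X$ in the field $k(X)K^{1/p}$. Then
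\[
pK_{X''}\sim\nu^*\bigl(pK_X-(p-1)G\bigr).
\]
\end{lem}
\begin{proof}
The annihilator $\cF$ of $\cG$ consists of the derivations which vanish on $K$. Its field of constants is $k(X)^pK$, and $\det\cF\sim G-K_X$. So \eqref{eq:foliation} reads $\rho^*K_{X/\cF}\sim pK_X-(p-1)G$. The $p$-th power map identifies the schemes $X''$ and $X/\cF$, and under this identification $\rho\nu$ is the Frobenius.
\end{proof}

\section{Slopes of sheaves over abelian varieties}\label{sec:slopes}
We first define the slope functions and list their formal properties. We then prove two estimates for Frobenius pushforwards, and a criterion for a slope to be positive.

\subsection{Two slope functions}
\begin{setting}
In Sections \ref{sec:slopes} and \ref{sec:heights} we fix a non-constant morphism $f\colon X\to B$ of projective varieties with $X$ normal, a finite morphism $\pi\colon B\to A$ to an abelian variety, and a very ample divisor $H$ on $B$.
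\end{setting}

A \emph{test curve} is a morphism $\gamma\colon C\to B$ with $\deg\gamma^*H>0$, where $C$ is a smooth connected projective curve over an algebraically closed extension of $k$. For a coherent sheaf $\cE$ on $B$ we put
\[
w_\gamma(\cE)=\inf\frac{\deg\cL}{\deg\sigma^*\gamma^*H}.
\]
The infimum runs over all finite covers $\sigma\colon C'\to C$ by smooth connected curves and all nonzero maps $\sigma^*\gamma^*\cE\to\cL$ to line bundles. It is $+\infty$ if $\gamma^*\cE$ is torsion. Thus $w_\gamma(\cE)\ge t$ means that $\gamma^*\cE/\text{torsion}$, formally twisted by $-t\gamma^*H$, is nef.

A \emph{generic curve} is a morphism $\Gamma\to X$ which sends the generic point to the generic point and whose composite with $f$ is a test curve. There is a generic curve through any nonempty finite set of closed points of $X$. Indeed, over an algebraic closure of $k(X)$ we can choose an irreducible curve through these points and the tautological point \cite[\S6]{Mum70}, and normalize it.

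\begin{defn}
We fix a generic curve $\Gamma$, and a \emph{slope function} $w$ of one of the following types.
\begin{enumerate}[label=(\Roman*)]
\item $B=A$, and $w$ is the infimum of the $w_\gamma$ over all test curves.
\item $f$ is surjective, and $w=w_\gamma$ for the composite $\gamma\colon\Gamma\to X\to B$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:slopes}
The following hold for coherent sheaves on $B$.
\begin{enumerate}[label=(\alph*)]
\item We have $w(\cO_B)=0$ and $w(\cE)>-\infty$. If $\cE'\to\cE\to\cE''\to0$ is exact, then
\[
w(\cE'')\ge w(\cE)\ge\min\{w(\cE'),w(\cE'')\}.
\]
\item We have $w(\cE\otimes\cE')\ge w(\cE)+w(\cE')$ and $w(F^*\cE)=p\,w(\cE)$.
\item In type (I), if $w(\cE)>-t$ for an integer $t$, then $\Sym^N\cE\otimes\cO_B(NtH)$ is globally generated for $N\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), a nonzero map from the pullback of $\cE$ to a line bundle is either nonzero on $\cE'$ or factors through $\cE''$. Moreover, $\cE$ is a quotient of a sum of copies of some $\cO_B(-jH)$.

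For (b), tensor products of nef $\Q$-twisted bundles on a curve are nef \cite{Bar71}, and nefness can be tested after a finite cover such as the Frobenius.

For (c), let $\xi$ be the tautological class on $\mathbb P(\cE)$. Then $\xi+t'H$ is nef for some $t'<t$, and $\xi+jH$ is ample for $j\gg0$. So $\xi+tH$ is ample. For $N\gg0$, the pushforward of its $N$-th multiple is globally generated and is the sheaf in question.
\end{proof}

\subsection{Frobenius pushforwards}
Let $q=p^e$ and $\cP=\cO_B\otimes_{\cO_B^q}\cO_B$. Let $I\subseteq\cP$ be the ideal of the diagonal. It is nilpotent, and $I/I^2=\Omega_B$. We have $F^{e*}F^e_*\cE=\cP\otimes_{\cO_B}\cE$, and we denote this $\cP$-module by $\cM$.

\begin{lem}\label{lem:push}
There is a constant $c_0$, independent of $e$ and $\cE$, such that $q\,w(F^e_*\cE)\ge w(\cE)-c_0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:slopes}(b) we have to bound $w(\cM)$ from below. Let $J\subseteq I$ be generated by the elements $g\otimes1-1\otimes g$, where $g$ comes from $A$. Then $J/IJ$ is a quotient of the trivial bundle $\pi^*\Omega_A$. The submodules $(J^jI^i+J^{j+1})\cM$, ordered lexicographically by $(j,i)$, form a finite filtration. Its graded piece of index $(j,i)$ is a quotient of
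\[
(\pi^*\Omega_A)^{\otimes j}\otimes\Omega_B^{\otimes i}\otimes\cE.
\]
In type (I) we have $J=I$, so only $i=0$ occurs and $c_0=0$ works.

In type (II), let $d=[k(B):k(\pi(B))]$. The generic stalk of $\cP/J$ is a local algebra of dimension at most $d$ over $k(B)$. So $I^d\subseteq J$ generically. The pieces with $i\ge d$ are therefore torsion and have slope $+\infty$. We can take $c_0=d\max\{0,-w(\Omega_B)\}$.
\end{proof}

If $\Omega_B$ has positive slope, then quotients of bounded rank satisfy a strictly better estimate.

\begin{lem}\label{lem:strict}
Assume that $w$ is of type (II) and that $\varepsilon=w(\Omega_B)>0$. Let $\cQ$ be a quotient of $F^e_*\cE$ of rank at most $r$, where $1\le r<q$. Then
\[
q\,w(\cQ)\ge w(\cE)+\frac{q\,\varepsilon}{pr}.
\]
\end{lem}
\begin{proof}
Let $\gamma'\colon C'\to B$ be the composite of $\gamma$ with a finite cover, and let $\gamma'^*\cQ\to\cL$ be nonzero. Pulling back by Frobenius gives a nonzero map $\psi\colon\gamma'^*\cM\to\cL^{q}$. Let $j$ be maximal such that $\psi$ is nonzero on $I^j\cM$. Since $I^j\cM/I^{j+1}\cM$ is a quotient of $\Omega_B^{\otimes j}\otimes\cE$, we get
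\[
q\deg\cL\ge(w(\cE)+j\varepsilon)\deg\gamma'^*H.
\]
It remains to show that $j\ge q/(pr)$. Let $q'$ be the least power of $p$ with $q'>j$. We claim that $q'\ge q/r$. This suffices: it implies $q'>1$, so that $j\ge q'/p$.

To prove the claim we may assume $q'\le q$. Put $K=k(B)$, which $\gamma'$ embeds into the function field of $C'$. Let $\chi$ be the induced additive map from the generic stalk of $\cE$ to that of $\cL$, so that $\psi(1\otimes s)=\chi(s)^q$. Choose $s$ with $\chi(s)\ne0$. For $g\in K^{q'}$ we have $g\otimes1-1\otimes g\in I^{q'}$, and hence
\[
\chi(gs)^q=g\,\chi(s)^q.
\]
So $\chi$ is injective on $K^{q'}s$. As $\chi$ factors through $\cQ$, this subspace of the generic stalk of $F^e_*\cE$ injects into that of $\cQ$. Therefore $r\ge[K^{q'}:K^q]\ge q/q'$.
\end{proof}

\subsection{Sheaves of positive slope}
\begin{lem}\label{lem:positive}
Let $f$ be surjective. Suppose that $\cE$ is generically generated by finitely many global sections $\theta_i$, and that for each $i$ there is a closed point $b_i\in B$ with $\theta_i\in\mathfrak m_{b_i}\cE_{b_i}$. Then $w(\cE)>0$ for some slope function of type (II).
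\end{lem}
\begin{proof}
Choose a generic curve $\Gamma$ which contains a point $P_i$ over each $b_i$. Let $\sigma\colon C'\to\Gamma$ be a finite cover and $\sigma^*\gamma^*\cE\to\cL$ a nonzero map. Some $\theta_i$ is sent to a nonzero section of $\cL$, and this section vanishes along $\sigma^*P_i$. So $\deg\cL\ge\deg\sigma$, and $w(\cE)\ge1/\deg\gamma^*H$.
\end{proof}

\section{Heights of divisors}\label{sec:heights}
We now use $w$ to define a concave function on divisors. Proposition \ref{prop:cartier} bounds its derivative in the direction of a splitting. Proposition \ref{prop:glue} combines the bounds given by finitely many splittings.

\subsection{Definition and first properties}
\begin{setting}
In addition to $w$, we fix an affine open subset $W\subseteq B$ which meets $f(X)$. We write $\Eff$ for the set of divisors on $X$ which are effective on $f^{-1}(W)$.
\end{setting}

\begin{defn}
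For $E\in\Eff$ we put
\[
\varphi_0(E)=\sup\bigl\{w(\cE)\ \big|\ \cE\subseteq f_*\cO_X(E)\text{ coherent},\ 1\in\cE(W)\bigr\}.
\]
The \emph{height} of $E$ is $\varphi(E)=\lim_{N\to\infty}\varphi_0(NE)/N$.
\end{defn}

\begin{lem}\label{lem:height}
The limit exists, is finite, and equals $\sup_N\varphi_0(NE)/N$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item The functions $\varphi_0$ and $\varphi$ are superadditive, and nonnegative on effective divisors. We have $\varphi(tE)=t\varphi(E)$ for $t\in\Q_{\ge0}$.
\item Let $L$ be a divisor, and let $g=\sum c_ig_i\neq0$ be a finite sum with $c_i\in\cO_B(W)$, $g_i\in k(X)^\times$ and $L+\dv g_i\in\Eff$. Then $\varphi(L+\dv g)\ge\min_i\varphi(L+\dv g_i)$.
\item If $\nu\colon X''\to X$ is finite and purely inseparable with $X''$ normal, then $\varphi(\nu^*E)=\varphi(E)$. Here the left side is defined using $f\nu$ and the same $w$.
\end{enumerate}
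\end{lem}
\begin{proof}
Taking $\cE=f_*\cO_X(E)$ shows $\varphi_0(E)>-\infty$. Taking the image of $\cO_B$ shows $\varphi_0(E)\ge0$ if $E\ge0$. Multiplication of subsheaves and Lemma \ref{lem:slopes} give superadditivity.

For an upper bound, choose a Cartier divisor $E_1\ge E$. If $\cE\subseteq f_*\cO_X(NE)$ contains $1$, then $f^*\cE\to\cO_X(NE_1)$ is nonzero on the generic curve $\Gamma$. So $\varphi_0(NE)\le N(E_1\cdot\Gamma)/(f^*H\cdot\Gamma)$. The first assertion now follows from Fekete's lemma, and (a) follows as well.

For (b), note that $\varphi_0(L+\dv g)$ is the supremum of the slopes of the subsheaves of $f_*\cO_X(L)$ which contain $g$ over $W$. Let $t$ be smaller than the minimum in the statement. There is a constant $c$ with $\varphi_0(j(L+\dv g_i))\ge jt-c$ for all $i$ and all $j\ge0$. So there is a constant $c'$ with $\varphi_0(NL+\dv g^\alpha)\ge Nt-c'$ for every monomial $g^\alpha$ of degree $N$ in the $g_i$. Now $g^N$ is an $\cO_B(W)$-linear combination of these monomials. Adding the corresponding subsheaves gives $\varphi_0(NL+\dv g^N)\ge Nt-c'$.

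For (c), the curve $\Gamma$ lifts to $X''$ after a finite cover, which does not change $w$. The inclusion $\cO_X(E)\subseteq\nu_*\cO_{X''}(\nu^*E)$ gives $\varphi(\nu^*E)\ge\varphi(E)$. Conversely, choose $q=p^e$ with $k(X'')^q\subseteq k(X)$. For $\cE\subseteq(f\nu)_*\cO_{X''}(\nu^*E)$, the $q$-th power map induces a map $F^{e*}\cE\to f_*\cO_X(qE)$. So $\varphi_0(qE)\ge q\varphi_0(\nu^*E)$, and we apply this to the multiples of $E$.
\end{proof}

\begin{defn}
Let $E\in\Eff$. A divisor $D$ is \emph{$E$-admissible} if $tE+D\in\Eff$ for some $t\in\Q_{\geq0}$. In this case the function $t\mapsto\varphi(tE+D)-t\varphi(E)$ is nondecreasing, and we put
\[
\lambda_E(D)=\sup_t\bigl(\varphi(tE+D)-t\varphi(E)\bigr)\in(-\infty,+\infty].
\]
\end{defn}

The following properties are immediate from Lemma \ref{lem:height}, and we use them freely.
\begin{enumerate}[label=(L\arabic*)]
\item The function $\lambda_E$ is superadditive, and homogeneous for positive rational scalars.
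\item We have $\lambda_E(E)=\varphi(E)$, and $\lambda_E(D)\ge\varphi(D)$ for $D\in\Eff$. In particular $\lambda_E(D)\ge0$ if $D\ge0$.
\item If $g=\sum c_ig_i\ne0$ with $c_i\in\cO_B(W)$, and all $D+\dv g_i$ are $E$-admissible, then $\lambda_E(D+\dv g)\ge\min_i\lambda_E(D+\dv g_i)$.
\item In the situation of Lemma \ref{lem:height}(c), we have $\lambda_{\nu^*E}(\nu^*D)=\lambda_E(D)$.
\end{enumerate}

\subsection{The inequality attached to a splitting}
\begin{prop}\label{prop:cartier}
Let $E\in\Eff$, and let $T$ be a rational splitting such that $K_T$ is $E$-admissible. Then $\lambda_E(K_T)\ge0$. If $w$ is of type (II) and $w(\Omega_B)>0$, then $\lambda_E(K_T)>0$.
\end{prop}
\begin{proof}
Let $q=p^e$ be the level of $T$. Choose $N\geq1$ such that $NE$ is integral and
\[
E'=NE+(q-1)K_T=NE-\Sigma_T
\]
lies in $\Eff$. By (L1) and the definition of $\lambda_E$, it suffices to show that $\varphi(E')\ge\varphi(NE)$, with strict inequality in the second case. Put
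\[
E_j=q^jE'+n_j\Sigma_T=(q^j-n_j)E'+n_jNE.
\]
Let $\cE\subseteq f_*\cO_X(E_j)$ with $1\in\cE(W)$. By \eqref{eq:iterate}, the map $T^j$ induces an $\cO_B$-linear map $F^{ej}_*\cE\to f_*\cO_X(E')$. Its image $\cQ$ contains $T^j(1)=1$ over $W$. Lemma \ref{lem:push} gives $q^jw(\cQ)\ge w(\cE)-c_0$. Taking the supremum over $\cE$, we obtain
\[
\varphi(E')\ge\varphi_0(E')\ge q^{-j}\Bigl(\varphi_0\bigl((q^j-n_j)E'\bigr)+\varphi_0(n_jNE)-c_0\Bigr).
\]
As $j\to\infty$ we have $n_j/q^j\to1/(q-1)$, so
\begin{equation}\label{eq:bootstrap}
\varphi(E')\ge\frac{q-2}{q-1}\,\varphi(E')+\frac1{q-1}\,\varphi(NE).
\end{equation}
Since $\varphi(E')$ is finite, this gives $\varphi(E')\ge\varphi(NE)$.

In the second case, the rank of $\cQ$ is at most the rank $r$ of $f_*\cO_X(E')$, which does not depend on $j$. For large $j$ we may use Lemma \ref{lem:strict} in place of Lemma \ref{lem:push}. This adds the positive term $w(\Omega_B)/(pr)$ to the right side of \eqref{eq:bootstrap}.
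\end{proof}

\subsection{From local to global}
\begin{prop}\label{prop:glue}
Let $(X,\Delta)$ be a pair, let $\mu\colon X'\to X$ be proper and birational with $X'$ normal, and let $X'=\bigcup X'_i$ be a finite open cover. Let $E\in\Eff$, $m\in\Q_{>0}$ and $t\in\mathbb R$. Assume the following.
\begin{enumerate}[label=(\arabic*)]
\item The divisor $E-m(K_X+\Delta)$ is $\Q$-Cartier and ample.
\item There are $E$-admissible divisors $D_i\sim_\Q K_X+\Delta$ with $\mu^*D_i\le0$ on $X'_i$ and $\lambda_E(D_i)\ge t$.
\end{enumerate}
Then $\varphi(E)\ge mt$.
\end{prop}
\begin{proof}
Choose finitely many effective divisors $U_j\sim_\Q E-m(K_X+\Delta)$ without a common point. Enumerate the divisors $mD_i+U_j$ as $E_1,\dots,E_l$. They are $E$-admissible, are $\Q$-linearly equivalent to $E$, and satisfy $\lambda_E(E_i)\ge mt$. Near every point of $X'$, one of the $\mu^*E_i$ is $\le0$.

Choose $N_0\ge1$ and rational functions $g_i$ with $\dv g_i=N_0(E_i-E)$. Since $\mu^*E\ge0$ over $W$, near every point of $X'$ over $W$ one of the functions $g_i^{-1}$ is regular.

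Let $\Lambda\subseteq k(X)$ be the subring generated by the $g_i$ and the image of $\cO_B(W)$. We claim that the $g_i$ generate the unit ideal of $\Lambda$. Otherwise there is a valuation ring of $k(X)$ which contains $\Lambda$ and has all $g_i$ in its maximal ideal. By properness it has a centre on $X'$ over $W$. It then contains some $g_i^{-1}$, a contradiction.

Hence, for some $N$, we can write
\[
1=\sum_{1\le|\alpha|\le N}c_\alpha g^\alpha,\qquad c_\alpha\in\cO_B(W).
\]
The divisors $NN_0E+\dv g^\alpha=N_0\bigl((N-|\alpha|)E+\sum_i\alpha_iE_i\bigr)$ are $E$-admissible. So (L1)--(L3) give
\[
N\varphi(E)\ge\min_{1\le j\le N}\bigl((N-j)\varphi(E)+j\,mt\bigr).
\]
Since $\varphi(E)$ is finite, we conclude that $\varphi(E)\ge mt$.
\end{proof}

\section{The Albanese morphism}\label{sec:albanese}
We begin with surjectivity for log canonical pairs, which follows quickly from Section \ref{sec:heights}. Next we prove a generation statement with a slope function of type (I). We combine it with a slope function of type (II) to prove the main theorem, and close with applications.

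\subsection{Log canonical pairs}
\begin{thm}\label{thm:lc}
Let $(X,\Delta)$ be a projective pair with $-(K_X+\Delta)$ nef. Assume that it is sharply $F$-pure, or that it is log canonical and admits a log resolution. Then the Albanese morphism $a\colon X\to A$ is surjective.
\end{thm}
\begin{proof}
Suppose that $Y=a(X)\ne A$. Let $S\subseteq A$ be the scheme-theoretic stabilizer of $Y$, and put $B=Y/S\subseteq A/S$. The map $A\to A/S$ is faithfully flat, and $Y$ is the preimage of $B$. So $B$ is a variety with trivial scheme-theoretic stabilizer. It is not a point, because $Y$ generates $A$. Let $f\colon X\to B$ be the induced surjection.

An invariant vector field on $A/S$ which is tangent to $B$ at all smooth points preserves the ideal of $B$. It thus lies in the Lie algebra of the stabilizer, and is zero. Dually, $H^0(A/S,\Omega_{A/S})$ is spanned by forms whose restrictions to $B$ vanish at some closed point. These forms generate $\Omega_B$. By Lemma \ref{lem:positive}, there is a slope function of type (II) with $w(\Omega_B)>0$. Fix any $W$.

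By Lemma \ref{lem:covered}, the pair is covered by finitely many splittings $T_i$. Let $E$ be an effective ample Cartier divisor whose support contains the supports of all $K_{T_i}$. By Proposition \ref{prop:cartier} there is $t>0$ with $\lambda_E(K_{T_i}+\Delta)\ge t$ for all $i$. The divisor $E-m(K_X+\Delta)$ is ample for every $m>0$. So Proposition \ref{prop:glue} gives $\varphi(E)\ge mt$ for every $m$. This contradicts the finiteness of $\varphi(E)$.
\end{proof}

\subsection{Generation after a fixed twist}
\begin{prop}\label{prop:generation}
Let $X$ be smooth and projective, let $(X,\Delta)$ be sharply $F$-pure, and let $a\colon X\to A$ be a non-constant morphism to an abelian variety. There is an effective integral divisor $R_1$ with the following property. If $L$ is an integral divisor such that $L-m(K_X+\Delta)$ is nef for some $m\in\Q_{>0}$, then $a_*\cO_X(L)$ is contained in the subsheaf of $a_*\cO_X(L+R_1)$ generated by global sections.
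\end{prop}
\begin{proof}
We use the slope function of type (I), where $H$ is effective and does not contain $a(X)$. Choose finitely many splittings $T_i$ such that near every point of $X$ some $K_{T_i}+\Delta$ is $\le0$. Let $U$ be an effective ample integral divisor whose support contains the supports of all $K_{T_i}$. Let $T$ and $R$ be as in Lemma \ref{lem:uniform}, and put
\[
g=\dim A,\qquad R_1=U+R+(g+2)a^*H.
\]

Let $W\subseteq A$ be an affine open subset meeting $a(X)$, and let $s\ne0$ be a section of $a_*\cO_X(L)$ over $W$. The divisor $E=L+\dv s+U$ lies in $\Eff$, and all $K_{T_i}$ are $E$-admissible. By Propositions \ref{prop:cartier} and \ref{prop:glue}, we have $\varphi(E)\ge0$. So there are a power $q_1$ of $p$ and a subsheaf $\cE\subseteq a_*\cO_X(q_1E)$ with $1\in\cE(W)$ and $w(\cE)>-q_1$.

Apply Lemma \ref{lem:slopes}(c) with $N$ a large power of $p$, and put $q=p^e=Nq_1$. It shows that $1$ is an $\cO_A(W)$-linear combination of global sections of $\cO_X(q(E+a^*H))$. Multiplying by $s^q$, we get
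\[
s^q=\sum_ic_i\sigma_i,\qquad c_i\in\cO_A(W),\quad\sigma_i\in H^0(X,qL'),\quad L'=L+U+a^*H.
\]
Hence $s=\sum_iT^e(c_i\sigma_i)$. By Lemma \ref{lem:uniform}, each $\sigma_i$ defines a map
\[
F^e_*\cO_A\to a_*\cO_X(L'+R),\qquad c\mapsto T^e(c\sigma_i).
\]
Ample line bundles on $A$ have no higher cohomology. So $F^e_*\cO_A\otimes\cO_A((g+1)H)$ is $0$-regular with respect to $H$, and therefore globally generated. It follows that each $T^e(c_i\sigma_i)$ is an $\cO_A(W)$-linear combination of global sections of $\cO_X(L+R_1)$.
\end{proof}

\subsection{Numerical dimension zero}
\begin{setting}
In this subsection $X$ is smooth and projective of dimension $n$, with Albanese morphism $a\colon X\to A$ and Stein factorization
\[
X\xrightarrow{\ f\ }B\xrightarrow{\ \pi\ }A.
\]
We assume that $a$ is \emph{not} a fibration, i.e.\ that $\pi$ is not an isomorphism. Then $B$ is normal of positive dimension. We put $V=H^0(A,\Omega_A)$. By a theorem of Igusa, the map $V\to H^0(X,\Omega_X)$ is injective \cite[Th\'eor\`eme 4]{Ser58}.
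\end{setting}

\begin{lem}\label{lem:forms}
There are a nonzero subspace $V_1\subseteq V$, a coherent subsheaf $\cE\subseteq\Omega_B$ which contains $V_1$ and is generically generated by it, and a slope function of type (II) with $w(\cE)>0$.
\end{lem}
\begin{proof}
For a big open subset $B^\circ$ of the smooth locus of $B$, let $V(B^\circ)\subseteq V$ be the span of those forms whose pullback to $B$ vanishes at some closed point of $B^\circ$.

We claim that $V(B^\circ)\ne0$. Otherwise $V\otimes\cO_{B^\circ}\to\Omega_{B^\circ}$ is injective on all fibres. Since $\dim B\le\dim V$, it is an isomorphism. So $\pi$ is surjective and \'etale on $B^\circ$, and hence \'etale by purity of the branch locus. By the theorem of Serre--Lang \cite[\S18]{Mum70}, $B$ is then an abelian variety. The universal property of $a$ implies that $\pi$ is an isomorphism, a contradiction.

Choose $B^\circ$ such that $V_1=V(B^\circ)$ has minimal dimension. Let $\cE\subseteq\Omega_B$ consist of the forms whose generic value lies in the $k(B)$-span of $V_1$. Then $\Omega_B/\cE$ is torsion-free. So $\cE$ is a subbundle of $\Omega_B$ on a smaller big open subset. By minimality, passing to this subset does not change $V_1$. Hence $V_1$ is spanned by forms which vanish at some closed point \emph{as sections of $\cE$}, and Lemma \ref{lem:positive} applies.
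\end{proof}

We fix this slope function, with its generic curve $\Gamma$, and any $W\subseteq B$.

\begin{lem}\label{lem:gain}
There are a divisor $\Theta\sim_\Q K_X$, a divisor $\Xi$, and $t>0$ with the following property. If $E$ is effective and its support contains that of $\Xi$, then $\Theta$ is $E$-admissible and $\lambda_E(\Theta)\ge t$.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:foliation} to the subfield $K=k(a(X))$. The sheaf $\cG\subseteq\Omega_X$ is generically spanned by $V$. By Igusa's theorem, we can choose $\theta_1\in V_1$ and $\theta_2,\dots,\theta_r\in V$ which form a generic basis of $\cG$. Let $G\ge0$ be the divisor of the section $\theta_1\wedge\dots\wedge\theta_r$ of $\det\cG$.

Since $\cG$ is saturated, local sections of $\cE$ pull back to sections of $\cG$. So we have a map
\[
\cE\to f_*\cO_X(G),\qquad\theta\mapsto\frac{f^*\theta\wedge\theta_2\wedge\dots\wedge\theta_r}{\theta_1\wedge\theta_2\wedge\dots\wedge\theta_r}.
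\]
Its image contains $1$. Therefore $\lambda_E(G)\ge\varphi(G)\ge w(\cE)>0$ for every $E\in\Eff$.

Let $\nu\colon X''\to X$ be the cover of Lemma \ref{lem:foliation}, and let $T''$ be any rational splitting of $k(X'')$. As $\nu$ is purely inseparable, there is a unique divisor $\Xi$ on $X$ with $\nu^*\Xi=K_{T''}$. By Lemma \ref{lem:foliation} it satisfies $\Xi\sim_\Q K_X-\frac{p-1}pG$. For $E$ as in the statement, Proposition \ref{prop:cartier} on $X''$ and (L4) give $\lambda_E(\Xi)\ge0$. We take $\Theta=\Xi+\frac{p-1}pG$ and any real $t$ with $0<t\le\frac{p-1}pw(\cE)$.
\end{proof}

\begin{thm}\label{thm:main}
In the above setting, let $(X,\Delta)$ be strongly $F$-regular and let $M$ be a nef divisor. Assume that $D=K_X+\Delta+M$ is pseudo-effective. Then there are an integral divisor $L_0$ and $c>0$ such that
\[
h^0(X,mD+L_0)\ge cm
\]
for all large $m$ with $mD$ integral. In particular $\kappa_\sigma(D)\ne0$.
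\end{thm}
\begin{proof}
We bound a height from below by a linear function of $m$, and from above by the number of sections.

\emph{The lower bound.} Let $\Theta$, $\Xi$ and $t$ be as in Lemma \ref{lem:gain}. Choose an effective integral divisor $P\ge\Theta+\Delta$. By strong $F$-regularity, there are a finite open cover $X=\bigcup X_i$ and splittings $T_i$ of levels $q_i$ with $K_{T_i}+\Delta\le-P/(q_i-1)$ on $X_i$. Put $\varepsilon=1/\max_iq_i$ and
\[
D_i=(1-\varepsilon)(K_{T_i}+\Delta)+\varepsilon(\Theta+\Delta)\sim_\Q K_X+\Delta.
\]
Since $\varepsilon\le(1-\varepsilon)/(q_i-1)$, we have $D_i\le0$ on $X_i$.

Let $U$ be an effective ample integral divisor whose support contains those of $\Xi$ and of all $K_{T_i}$. Put $\delta=\varepsilon t>0$. By Proposition \ref{prop:cartier} and Lemma \ref{lem:gain}, for every $E\ge U$ the $D_i$ are $E$-admissible and satisfy $\lambda_E(D_i)\ge\delta$.

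Now let $m\geq1$ be such that $mD$ is integral. As $mD+U$ is big, there is a divisor $E\sim_\Q mD+2U$ with $E\ge U$. The divisor $E-m(K_X+\Delta)\sim_\Q mM+2U$ is ample. So Proposition \ref{prop:glue} gives $\varphi(E)\ge m\delta$. Hence we can find $N\ge1$ such that $L=NE$ is integral and linearly equivalent to $N(mD+2U)$, together with a nonzero subsheaf $\cF\subseteq f_*\cO_X(L)$ such that
\begin{equation}\label{eq:lower}
w(\cF)\ge N(m\delta-1).
\end{equation}

\emph{The upper bound.} Let $R_1$ be as in Proposition \ref{prop:generation}, and let $Q$ be $L+R_1$ minus the fixed divisor of $|L+R_1|$. That proposition shows $a_*\cO_X(L)\subseteq a_*\cO_X(Q)$. Since $\pi$ is affine, we get $\cF\subseteq f_*\cO_X(Q)$. The map $f^*\cF\to\cO_X(Q)$ is nonzero on $\Gamma$, so
\[
w(\cF)\le\frac{Q\cdot\Gamma}{f^*H\cdot\Gamma}\le c_1\,Q\cdot U^{n-1}.
\]
The constant $c_1>0$ depends only on $\Gamma$, $H$ and $U$. It exists because intersection with $U^{n-1}$ is positive on every nonzero pseudo-effective class.

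Let $\mu\colon\widetilde X\to X$ be the normalized blow-up of the base ideal of $|Q|$, and let $\widetilde Q$ be the free part of $\mu^*|Q|$. Then $\widetilde Q$ is nef and pushes forward to the class of $Q$. Hence
\[
\vol(Q+NU)\ge(\widetilde Q+N\mu^*U)^n\ge N^{n-1}\,Q\cdot U^{n-1}.
\]
On the other hand, $N(mD+3U+R_1)-(Q+NU)$ is linearly equivalent to an effective divisor. With $R$ as in Lemma \ref{lem:uniform} and $L_0=3U+R_1+R$, we get
\[
\vol(Q+NU)\le N^n\vol(mD+3U+R_1)\le N^n\,n!\,h^0(mD+L_0).
\]
Together these estimates give $w(\cF)\le N\,c_1n!\,h^0(mD+L_0)$. Comparing with \eqref{eq:lower}, we find
\[
m\delta-1\le c_1n!\,h^0(mD+L_0).
\]
None of $\delta$, $c_1$ and $L_0$ depends on $m$, so the theorem follows.
\end{proof}

\subsection{Applications}
\begin{cor}\label{cor:kawamata}
Let $X$ be smooth and projective, let $(X,\Delta)$ be strongly $F$-regular, and let $M$ be nef. If $\kappa_\sigma(K_X+\Delta+M)=0$, then the Albanese morphism of $X$ is a fibration. Moreover $b_1(X)\le2\dim X$, with equality if and only if $X$ is birational to an abelian variety.
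\end{cor}
\begin{proof}
The first assertion is Theorem \ref{thm:main}. For the second, recall that $b_1(X)=2\dim A$. A fibration between varieties of the same dimension is birational. Conversely, the Albanese variety is a birational invariant of smooth projective varieties.
\end{proof}

\begin{cor}\label{cor:klt}
Let $(X,\Delta)$ be a projective klt pair which admits a log resolution, and assume that $-(K_X+\Delta)$ is nef. Then the Albanese morphism $a\colon X\to A$ is a fibration.
\end{cor}
\begin{proof}
Let $\mu\colon X'\to X$ be a log resolution, and put $M=-\mu^*(K_X+\Delta)$. We have $K_{X'}+\Delta^++M=\Delta^-$, where $\Delta^+\ge0$ has simple normal crossing support and coefficients less than $1$, and $\Delta^-\ge0$ is exceptional. For every integral divisor $L$ we have $h^0(\lfloor m\Delta^-\rfloor+L)\le h^0(X,\mu_*L)$. So $\kappa_\sigma(\Delta^-)=0$. By Corollary \ref{cor:kawamata}, the Albanese morphism $X'\to A'$ is a fibration.

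The morphism $a\mu$ factors through a morphism $A'\to A$. In its Stein factorization $A'\to A''\to A$, the variety $A''$ is abelian. The fibration $X'\to A''$ contracts the fibres of $\mu$, and hence descends to a fibration $X\to A''$. By the universal property of $a$, this factors through a surjection $A\to A''$, and the composite $A\to A''\to A$ is the identity. Therefore $A''\cong A$.
\end{proof}

Our last example shows that the klt assumption is needed in Corollary \ref{cor:klt}. Compare the inseparable case of the canonical bundle formula in \cite{CWZ23}, where the klt assumption also enters.

\begin{exmpl}\label{ex:lc}
Let $p=2$, let $C$ be a supersingular elliptic curve, and put $S=C\times C$. The invariant vector fields $\partial_1,\partial_2$ of the two factors satisfy $\partial_i^2=0$. Let $h$ be a non-constant rational function on the second factor, and let $P\neq0$ be the polar divisor of $h^2$ on $S$.

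The vector field $\partial_2+h^2\partial_1$ has square zero. It spans a subbundle $\cF\cong\cO_S(-P)$ of $T_S$. The quotient $\rho\colon S\to Y=S/\cF$ is thus a flat double cover of a smooth surface, and $\rho^*K_Y\sim P$ by \eqref{eq:foliation}. In particular, $Y$ is not an abelian surface. Since $Y$ is finite over the Frobenius twist of $S$, its Albanese morphism is finite. So this morphism is not a fibration.

Let $X=\mathbb P(\rho_*\cO_S)$, a $\mathbb P^1$-bundle over $Y$. It contains $S$ as a smooth divisor of degree two on the fibres. Hence $K_X+S$ is pulled back from $Y$. Its restriction to $S$ is $K_S\sim0$, and $\rho$ is surjective, so $K_X+S\equiv0$. The pair $(X,S)$ is log canonical. The Albanese morphism of $X$ is the composite of $X\to Y$ with that of $Y$, and is not a fibration.
\end{exmpl}

\end{document}
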